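\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{quest}{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}

\title{Asphericity of subsets in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact two-dimensional absolute retract with a closed subset none of whose higher homotopy groups vanishes. This disproves the generalized Whitehead conjecture of Lytchak and Stadler. For spaces with an upper curvature bound, we deduce their conjecture from the recent solution of Whitehead's original problem.
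\end{abstract}

\maketitle

\section{Introduction}

A space is \emph{aspherical} if every map from a sphere $\Sph^k$, $k\geq 2$, into it is null-homotopic. Lytchak and Stadler conjectured that in dimension two this property passes from a space to all of its subsets, \cite[Conjecture~1]{LS}. Our main result disproves this.

\begin{thm}\label{thm_example}
There is a compact, contractible and locally contractible geodesic space $X$ of dimension two which contains a Peano continuum $A$ such that $\pi_k(A)\otimes\Q$ has uncountable dimension for every $k\geq 2$.
\end{thm}

In particular, $X$ is an absolute retract. It consists of a sequence of finite euclidean complexes glued along one segment, it has finite area, and it arises from $A$ by attaching a null sequence of $2$-cells. All open subsets of $X$ are aspherical. The essential $2$-spheres which we find in $A$ are Lipschitz and non-zero in singular homology. So even the vanishing of $H_2$, which is obvious for subcomplexes of a contractible $2$-complex, fails for closed subsets of two-dimensional absolute retracts.

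Several results had pointed in favor of the conjecture. One-dimensional spaces are aspherical by \cite{CF}, and planar sets by \cite{CCZ}. In a two-dimensional space of non-positive curvature, neighborhood retracts are aspherical and Lipschitz spheres of dimension at least two can be filled within their images, \cite{LS}. In the opposite direction, Eda, Karimov and Repov\v s found two-dimensional cell-like Peano continua which are not aspherical, \cite{EKR1,EKR2}. Our spheres, and the way we detect them, are modelled on the alternating cone of \cite{EKR2}. What is new is the mechanism which places such a sphere inside a contractible space of the same dimension.

An upper curvature bound, of whatever sign, rules out such examples:

\begin{thm}\label{thm_cba}
Let $X$ be an aspherical space of curvature bounded above and dimension at most two. Then every subset of $X$ is aspherical.
\end{thm}

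Neither local compactness nor geodesic completeness is assumed. The non-positively curved case is the one singled out in \cite{LS}. Since every simplicial $2$-complex carries a CAT(1) metric, we obtain:

\begin{cor}\label{cor_complex}
Every subset of an aspherical two-dimensional simplicial complex is aspherical.
\end{cor}

For subcomplexes this is Whitehead's problem \cite{Wh}, which has just been solved in the preprint \cite{BIKM}. We use that result as an input for Theorem~\ref{thm_cba} and do not reprove it. It enters only through Proposition~\ref{prop_open}. Theorem~\ref{thm_example} is independent of it, and so is Theorem~\ref{thm_cba} for complete spaces of non-positive curvature.

Theorem~\ref{thm_cba} follows from a more precise statement, a two-dimensional analog of the factorization of maps through dendrites.

\begin{thm}\label{thm_factor}
Let $X$ be as in Theorem~\ref{thm_cba} and let $Z$ be a simply connected compact polyhedron. Then every continuous map $Z\to X$ factors through a continuous surjection $Z\to Y$ onto a compact absolute retract of dimension at most two.
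\end{thm}

Our results leave one natural version of the conjecture undecided.

\begin{quest}
Is every open subset of a two-dimensional absolute retract aspherical?
\end{quest}

\bigskip

\noindent{\bf Sketch of proof.}
Suppose that a small loop can be moved along a segment, staying small, and that it becomes trivial at both ends but nowhere in between. It then sweeps out a thin sphere. An infinite sum of ever thinner spheres of this kind is essential, because its equator is not a finite product of commutators. In the alternating cone, the loop is the commutator of two circles which travel along with it. This is not possible in a two-dimensional absolute retract, where the tube traced by a small circle would close up to a $2$-cycle. We use instead an iterated commutator, arranged like Pascal's triangle, which can be rewritten in new letters at every step of its way. The word travels the whole segment, while each letter can be killed within one step.

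For Theorem~\ref{thm_factor}, we show that a finite union of small balls meets any further small ball in a set homotopy equivalent to a graph. This provides two-dimensional complexes to which \cite{BIKM} applies. A tower of coverings then lifts the given map to contractible spaces which are uniformly locally contractible and in which its image is almost dense. The absolute retract is a limit of these spaces.

\section{Metric geometry}

\subsection{Basics and notation}
Our references are \cite{AKP,BH} for CAT($\kappa$) spaces and \cite{Ha} for algebraic topology. We write $|x,y|$ for distances and $B_r(x)$, $\bar B_r(x)$ for open and closed balls. Homology is singular, with integer coefficients unless indicated otherwise. We set $\N=\{1,2,\dots\}$.

A space is \emph{weakly contractible} if it is non-empty, path connected and has trivial homotopy groups. For a compact metric space of finite dimension the following are equivalent, \cite[Chapter~V]{Bo}: it is an absolute retract; it is contractible and locally contractible; it is weakly contractible and locally $k$-connected for all $k$.

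A metric space has \emph{curvature bounded above} if, for some $\kappa$, each point has a CAT($\kappa$) neighborhood; CAT($\kappa$) spaces are understood to be complete. The dimension of such a space is the supremum of the covering dimensions of its compact subsets. If it is at most two, then $H_k(U,V)=0$ for all open sets $V\subset U$ and all $k\geq 3$, \cite{Kl}. Both conditions are local, the latter by excision. In particular, in such a space
\begin{equation}\label{eq_hom}
H_k(V)=0\quad\text{for all }k\geq 2,
\end{equation}
whenever $V$ is an open subset of a weakly contractible open set.

We will need two further results.

\begin{thm}[{\cite[Theorem~7.4]{St}}]\label{thm_stallings}
Let $G$ be a group with $H_2(G;\Q)=0$. Then elements of $G$ which are linearly independent in $H_1(G;\Q)$ form a basis of a free subgroup.
\end{thm}

\begin{thm}[\cite{BIKM}]\label{thm_whitehead}
Every subcomplex of a contractible two-dimensional CW complex is aspherical.
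\end{thm}

\subsection{Small balls}\label{sec_small}
Let $X$ have curvature bounded above. After rescaling we may take $\kappa=1$. We call an open ball $B_r(x)$ \emph{small} if $10r<1$ and $\bar B_{10r}(x)$ is CAT(1). For each compact set there is $r_0>0$ such that all balls of radius at most $r_0$, centered within distance $r_0$ of this set, are small.

Consider finitely many small balls, one of which meets all the others. Let $B_r(z)$ be one of largest radius. Then all of them lie in $B_{5r}(z)$, so they are convex subsets of the CAT(1) space $\Omega=\bar B_{10r}(z)$. In particular, their non-empty intersections are contractible.

The function $|z,\cdot|^2$ is strongly convex on $\Omega$. Hence every non-empty closed convex subset of $\Omega$ has a unique point closest to $z$. For a decreasing sequence of such subsets, these points form a Cauchy sequence, so the intersection is non-empty.

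\section{Commutators}

We write $[u,v]=uvu^{-1}v^{-1}$. Let $c_0,\dots,c_n$ be a basis of a free group. For $0\leq i\leq j\leq n$, define
\begin{equation}\label{eq_pascal}
T_{i,i}=c_i,\qquad T_{i,j}=[T_{i,j-1},T_{i+1,j}]\quad\text{if } i<j.
\end{equation}

\begin{lem}\label{lem_pascal}
All elements $T_{i,j}$ are non-trivial.
\end{lem}

\begin{proof}
We use induction on $j-i$. If $T_{i,j}=1$, then the non-trivial elements $T_{i,j-1}$ and $T_{i+1,j}$ commute, so they have a common non-trivial power. This is impossible, since setting $c_i=1$ kills the first element and leaves the second unchanged.
\end{proof}

The next estimate goes back to Griffiths \cite{Gr} for $m=1$. We prove it with Rolli's quasimorphisms \cite{Ro}.

\begin{lem}\label{lem_length}
Let $G=G_1*\dots*G_N$ with $N\geq 2$, and let $\gamma_i\in G_i$ have infinite order. If $(\gamma_1\cdots\gamma_N)^m$ is a product of $c$ commutators for some $m\geq 1$, then $N\leq 12c$.
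\end{lem}

\begin{proof}
Give $\gamma_i^{\pm1}$ the value $\pm1$ and all other elements of $G_i$ the value $0$. For $g\in G$, let $\Phi(g)$ be the sum of the values of the syllables in the normal form of $g$. Then $\Phi(g^{-1})=-\Phi(g)$. When two normal forms are multiplied, some pairs of inverse syllables cancel and at most one further pair merges. Thus
\[|\Phi(gg')-\Phi(g)-\Phi(g')|\leq 3.\]
It follows that $|\Phi|\leq 12c$ on products of $c$ commutators. On $(\gamma_1\cdots\gamma_N)^m$ the value of $\Phi$ is $mN$.
\end{proof}

\section{Reduction to a transport Lemma}

Set $J=[0,1]$. For $t\in\R$, let $\bar t$ be the point of $J$ closest to $t$. The following lemma provides the pieces of our example and will be proved in the next section.

\begin{lem}\label{lem_transport}
For every $n\in\N$ there are a finite two-dimensional euclidean complex $P$, subcomplexes $J\subset M\subset P$ and a $1$-Lipschitz retraction $p:P\to J$ with the following properties.
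\begin{enumerate}
\item The area of $P$ is at most $(n+1)2^{-n}$. Each $x\in P$ is joined to $p(x)$ by a curve of length at most $2^{-n}$, which lies in $M$ if $x\in M$. The set $P\setminus M$ is a disjoint union of open $2$-cells of diameter at most $2^{-n}$.
\item Every two-dimensional subcomplex $L$ of a simplicial subdivision of $P$ has an edge, not contained in $J$, which belongs to exactly one triangle of $L$.
\item There is a homotopy $H_t:P\to P$ from the identity to $p$, fixing $J$, such that $|p(H_t(x))-p(x)|\leq \frac 2n$ for all $x$ and $t$.
\item There is a map $\varphi:[0,2^{-n}]\times[-1,2]\to M$, $1$-Lipschitz in each variable, such that $p(\varphi(s,t))=\bar t$ everywhere and $\varphi(s,t)=\bar t$ on the boundary of the rectangle. The loop $\varphi(\cdot,\frac12)$ has infinite order in the fundamental group of $M\cap p^{-1}((0,1))$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm_example}]
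Let $P_n$, $M_n$, $\varphi_n$ be given by Lemma~\ref{lem_transport}. Glue all the $P_n$ along $J$ and denote the resulting length space by $X$. Set $A=\bigcup_n M_n$. The retractions combine to a $1$-Lipschitz map $p:X\to J$.

By (1), the space $X$ is compact, hence geodesic, and has finite area. It has dimension two by the countable sum theorem. Also by (1), the set $A$ is compact in its own intrinsic metric. Therefore it is a Peano continuum.

Let $X_N=J\cup P_1\cup\dots\cup P_N$. The homotopy in (3) moves the points of $P_n$ by at most $\frac2n+2^{1-n}$. Applying these homotopies simultaneously for all $n>N$, we obtain a continuous deformation retraction of $X$ onto the polyhedron $X_N$. For $N=0$ this shows that $X$ is contractible. As $N\to\infty$, the diameters of the tracks tend to zero uniformly. Since $X_N$ is locally contractible, so is $X$.

The same deformation moves any sphere in an open set $U\subset X$, within $U$, to a compact subpolyhedron of some $X_N$. By (2), this subpolyhedron collapses to a graph. Thus open subsets of $X$ are aspherical, as claimed in the introduction.

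We turn to the homotopy groups of $A$. For $\Lambda\subset\N$, define $f_\Lambda:[0,1]\times[-1,2]\to A$ by
\[
f_\Lambda(s,t)=
\begin{cases}
\varphi_n(s-2^{-n},t) & \text{if } 2^{-n}\leq s\leq 2^{1-n}\text{ and }n\in\Lambda,\\
\bar t & \text{otherwise.}
\end{cases}
\]
This map is $1$-Lipschitz in each variable and equals $\bar t$ on the boundary. Identify the sides $s=0$ and $s=1$, and close the resulting cylinder by two discs on which $f_\Lambda$ is constant. In this way $f_\Lambda$ becomes a Lipschitz $2$-sphere in $A$.

Consider the open subsets
\[A_-=A\cap p^{-1}([0,1)),\qquad A_+=A\cap p^{-1}((0,1]),\qquad A_0=A_-\cap A_+\]
of $A$. The two halves of the sphere $f_\Lambda$ lie in $A_-$ and $A_+$. Hence, with a suitable orientation, the Mayer--Vietoris homomorphism $\partial:H_2(A)\to H_1(A_0)$ sends $[f_\Lambda]$ to the class of the loop $\gamma_\Lambda=f_\Lambda(\cdot,\frac12)$.

Fix an uncountable family $\mathcal F$ of infinite subsets of $\N$, any two of which have finite intersection. We claim that the classes $[\gamma_\Lambda]$, $\Lambda\in\mathcal F$, are linearly independent in $H_1(A_0)$.

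Otherwise there are distinct $\Lambda_1,\dots,\Lambda_r\in\mathcal F$ and integers $m_i$, with $m_1\geq1$, such that $\gamma_{\Lambda_1}^{m_1}\cdots\gamma_{\Lambda_r}^{m_r}$ is a product of some number $c\geq 1$ of commutators in $\pi_1(A_0)$. Choose a finite set $I\subset\Lambda_1$ with more than $12c$ elements which is disjoint from $\Lambda_2,\dots,\Lambda_r$. Applying $p$ on all $M_n$ with $n\notin I$, we retract $A_0$ onto $\bigcup_{n\in I}(M_n\cap A_0)$. The fundamental group of this union is the free product of the groups $\pi_1(M_n\cap A_0)$, $n\in I$. The retraction kills $\gamma_{\Lambda_2},\dots,\gamma_{\Lambda_r}$. By (4), it sends $\gamma_{\Lambda_1}$ to a product of elements of infinite order, one from each factor. This contradicts Lemma~\ref{lem_length} and proves the claim.

Thus the spheres $f_\Lambda$, $\Lambda\in\mathcal F$, are linearly independent in $H_2(A)$, which settles the case $k=2$.

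For general $k$, replace $A_0$ and $A_\pm$ by the realizations of their singular complexes. Then $A$ is weakly equivalent to the double mapping cylinder $\hat A$ of $A_-\leftarrow A_0\to A_+$. Collapsing its ends gives a map from $\hat A$ to the suspension $\Sigma A_0$, which induces $\partial$ on $H_2$. Given distinct $\Lambda_1,\dots,\Lambda_r\in\mathcal F$, choose homomorphisms $\xi_i:H_1(A_0)\to\Q$ with $\xi_i[\gamma_{\Lambda_j}]=\delta_{ij}$, and represent them by maps $A_0\to K(\Q,1)$. The spheres $f_{\Lambda_j}$, the pinch map and the suspensions of the $\xi_i$ yield
\[\bigvee_{j=1}^r\Sph^2\longrightarrow\hat A\longrightarrow\Sigma A_0\longrightarrow\bigvee_{i=1}^r\Sigma A_0\longrightarrow\bigvee_{i=1}^r\Sigma K(\Q,1).\]
The composition is a rational homology equivalence of simply connected spaces. So it is an isomorphism on rational homotopy groups.

Consequently, the map from the CW wedge $\bigvee_{\mathcal F}\Sph^2$ to $A$ is injective on rational homotopy groups. By Hilton's theorem \cite{Hi}, we have $\pi_k(\Sph^2\vee\Sph^2)\otimes\Q\neq0$ for all $k\geq2$. Splitting $\mathcal F$ into pairs, we see that $\pi_k(A)\otimes\Q$ has uncountable dimension.
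\end{proof}

\section{Proof of the transport Lemma}

\subsection{The complex}
Fix $n$. Let $R$ be a rose with oriented petals $a_0,\dots,a_n$. We regard words in these letters as edge loops in $R$, and we never reduce them. For $0\leq h\leq n$, define substitutions $\lambda_h$ and $\rho_h$ recursively by
\[
\lambda_h(a_k)=
\begin{cases}
[a_k,\lambda_h(a_{k+1})] & k<h,\\
a_k & k\geq h,
\end{cases}
\qquad
\rho_h(a_k)=
\begin{cases}
a_k & k\leq h,\\
[\rho_h(a_{k-1}),a_k] & k>h.
\end{cases}
\]
We view them as maps $R\to R$. Note that $\lambda_0$ and $\rho_n$ are the identity.

Take copies $R_0,\dots,R_n$ of $R$ and cylinders $C_h=R\times[\frac hn,\frac{h+1}n]$ for $0\leq h<n$. Attach the lower end of $C_h$ to $R_h$ by $\lambda_h$, and its upper end to $R_{h+1}$ by $\rho_{h+1}$. Call the resulting complex $Q$. The vertex of $R$ traces out a copy of $J$ in $Q$. For each $h$, attach a disc $D_h$ along the petal $a_h$ of $R_h$, and set
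\[M=Q\cup D_0\cup D_n,\qquad P=Q\cup D_0\cup D_1\cup\dots\cup D_n.\]
Let $p:P\to J$ be the second coordinate on $C_h$ and the constant $\frac hn$ on $R_h\cup D_h$.

We label the petals by the elements \eqref{eq_pascal}, according to the following table.
\[
\begin{array}{c|ccc}
 & k<h & k=h & k>h\\ \hline
a_k\text{ in }R_h & T_{k,h-1} & T_{h,h} & T_{h+1,k}\\
a_k\text{ in }C_h & T_{k,h} & T_{h,h} & T_{h+1,k}
\end{array}
\]
The attaching maps preserve labels. Indeed, for $k<h$, descending induction on $k$ shows that the word $\lambda_h(a_k)$ in $R_h$ evaluates to $[T_{k,h-1},T_{k+1,h}]=T_{k,h}$. For $k>h+1$, ascending induction shows that the word $\rho_{h+1}(a_k)$ in $R_{h+1}$ evaluates to $[T_{h+1,k-1},T_{h+2,k}]=T_{h+1,k}$. In all other cases a petal is attached to a single petal with the same label. Hence the labels define a homomorphism $\theta$ from $\pi_1(Q)$ to the free group on $c_0,\dots,c_n$.

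Give each petal with label $T_{i,j}$ the length $4^{j-i}8^{-n}$. By the same inductions, every petal is attached to a word of its own length, and we let the attaching maps preserve arc length. Give $C_h$ the product metric. Let $D_h$ be a flat equilateral triangle of perimeter $8^{-n}$, with one corner on $J$. Then $P$ is a euclidean complex, $p$ is $1$-Lipschitz, and all petals have length at most $2^{-n-2}$. This implies (1).

\subsection{Free edges}
Denote by $e_{h,k}$ the petal $a_k$ of $R_h$. We assign to it a $2$-cell $\sigma_{h,k}$, namely the disc $D_h$ if $k=h$, the cell swept out by $a_k$ in $C_{h-1}$ if $k<h$, and the cell swept out by $a_k$ in $C_h$ if $k>h$. Every $2$-cell of $P$ occurs exactly once. We call $|h-k|$ the \emph{weight} of $e_{h,k}$ and of $\sigma_{h,k}$.

The boundary of $\sigma_{h,k}$ runs exactly once over $e_{h,k}$, and otherwise only over $J$ and over petals of smaller weight. Indeed, for $k<h$ these petals are the $e_{h-1,l}$ with $k\leq l\leq h-1$. For $k>h$ they are the $e_{h+1,l}$ with $h+1\leq l\leq k$.

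Let $L$ be as in (2). Among the $2$-cells containing a triangle of $L$, choose a cell $\sigma_{h,k}$ of maximal weight. If $L$ does not contain all triangles of this cell, then we find the required edge in the interior of the cell. Otherwise any edge in $e_{h,k}$ will do, since all other $2$-cells attached along $e_{h,k}$ have larger weight. This proves (2). In particular, every subcomplex of $P$ collapses to a graph and is aspherical.

\subsection{The contraction}
For integers $a\leq b$, let $P[a,b]$ be the subcomplex $p^{-1}([\frac an,\frac bn]\cap J)$. We claim that each petal $e_{h,k}$ is null-homotopic in $P[h-1,h+1]$.

For $k=h$ it bounds $D_h$. For $k<h$ it is homotopic, through $C_{h-1}$, to the loop $\lambda_{h-1}(a_k)$ in $R_{h-1}$. This word lies in the normal closure of $a_{h-1}$, so it is trivial in $R_{h-1}\cup D_{h-1}$. For $k>h$ the petal is homotopic to $\rho_{h+1}(a_k)$, which is trivial in $R_{h+1}\cup D_{h+1}$ for the same reason.

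Choose based null-homotopies of all petals as in the claim. They define a homotopy from the identity to $p$ on the $1$-skeleton of $P$, fixing $J$. Any $2$-cell $\sigma$ lies in some $P[h,h+1]$. On the boundary of $\sigma\times[0,1]$ the homotopy is now prescribed, and it takes values in $P[h-1,h+2]$. Since this subcomplex is aspherical, the homotopy extends over $\sigma$ within it. This proves (3).

\subsection{The travelling loop}
We now spell $T_{0,n}$ in the letters of each cylinder. For $0\leq h<n$, define words
\[
w^h_{i,h}=a_i\quad(i\leq h),\qquad w^h_{h+1,j}=a_j\quad(j>h),\qquad w^h_{i,j}=[w^h_{i,j-1},w^h_{i+1,j}]\quad(i\leq h<j).
\]
In $C_h$, the word $w^h_{i,j}$ evaluates to $T_{i,j}$ and has length $4^{j-i}8^{-n}$. Set $g_h=w^h_{0,n}$. This is a loop of length $2^{-n}$.

\begin{lem}\label{lem_match}
For $0<h<n$, the words $\lambda_h(g_h)$ and $\rho_h(g_{h-1})$ agree letter by letter.
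\end{lem}

\begin{proof}
For $i\leq h\leq j$, put $u_{i,j}=\lambda_h(w^h_{i,j})$ and $v_{i,j}=\rho_h(w^{h-1}_{i,j})$. The definitions give, for $i<h<j$,
\[
u_{h,h}=a_h,\quad u_{i,h}=[a_i,u_{i+1,h}],\quad u_{h,j}=[u_{h,j-1},a_j],\quad u_{i,j}=[u_{i,j-1},u_{i+1,j}].
\]
Here the second identity is the recursion for $\lambda_h$, and the last two come from the recursion for $w^h$. The words $v_{i,j}$ satisfy the same four identities. For them, the third is the recursion for $\rho_h$, and the second and fourth come from the recursion for $w^{h-1}$. Induction on $j-i$ gives $u_{i,j}=v_{i,j}$.
\end{proof}

\subsection{Conclusion}
It remains to verify (4). Parametrize $g_h$ by arc length and put
\[\varphi(s,t)=(g_h(s),t)\in C_h\qquad\text{for }\tfrac hn\leq t\leq\tfrac{h+1}n.\]
By Lemma~\ref{lem_match}, this defines a map $[0,2^{-n}]\times[0,1]\to Q$, which is $1$-Lipschitz in each variable. All loops $\varphi(\cdot,t)$ are sent by $\theta$ to $T_{0,n}$. By Lemma~\ref{lem_pascal}, they have infinite order in $\pi_1(Q)$. Since $M\cap p^{-1}((0,1))\subset Q$, the last assertion of (4) follows.

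The loop $\varphi(\cdot,0)$ is the word $g_0=[\dots[[a_0,a_1],a_2],\dots,a_n]$ in $R_0$. As $t$ decreases from $0$ to $-\frac12$, we contract all occurrences of $a_0^{\pm1}$ across $D_0$, by homotheties centered at the corner on $J$. The resulting loop is null-homotopic in $R_0$, so it lifts to a loop in the universal covering tree. As $t$ decreases from $-\frac12$ to $-1$, we contract this lift along geodesics to its base point. Both homotopies fix the base point and are $1$-Lipschitz in each variable.

In the same way, for $t\in[1,2]$, we contract $g_{n-1}=[a_0,[a_1,\dots,[a_{n-1},a_n]\dots]]$ in $R_n\cup D_n$. This completes the proofs of Lemma~\ref{lem_transport} and Theorem~\ref{thm_example}. \qed

\section{Limits of contractible spaces}

The rest of the paper is devoted to Theorem~\ref{thm_factor}. We begin with a version of a well-known stability property of uniformly locally contractible spaces, compare \cite{Pe}. We include a proof, since our spaces are not compact.

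\begin{lem}\label{lem_limit}
Let $r_0>0$ and let $E_k$ be weakly contractible metric spaces. Suppose that, for $0<r\leq r_0$, every subset of $E_k$ of diameter less than $r$ lies in a weakly contractible subset of diameter at most $2r$. If the $E_k$ converge in the Gromov--Hausdorff sense to a compact space $Y$ of finite dimension, then $Y$ is an absolute retract.
\end{lem}

\begin{proof}
Call a map \emph{$\delta$-continuous} if each point has a neighborhood whose image has diameter less than $\delta$. Fix $m\geq1$ and set $C=5^m+1$. We first observe:

\smallskip
\noindent$(*)$ Let $D_0\subset D$ be compact polyhedra of dimension at most $m$, and let $C\delta\leq r_0$. If $g:D\to E_k$ is $\delta$-continuous and $g|_{D_0}$ is continuous, then $g$ is $C\delta$-close to a continuous map which agrees with $g$ on $D_0$.
\smallskip

Indeed, triangulate the pair so finely that all simplices have images of diameter less than $\delta$. Keep $g$ on $D_0$ and on the vertices. By assumption, we can extend it skeleton by skeleton so that $j$-simplices have images of diameter less than $5^j\delta$.

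Choose maps $\alpha_k:Y\to E_k$ and $\beta_k:E_k\to Y$ which change distances by at most $\eta_k$, such that $\beta_k\alpha_k$ is $\eta_k$-close to the identity, where $0<\eta_k\to0$. Let $D$ be the $m$-ball and let $g:\partial D\to Y$ be continuous and non-constant. For large $k$, by $(*)$, the map $\alpha_kg$ is $2C\eta_k$-close to a continuous map $g_k$. Any continuous extension $G_k:D\to E_k$ of $g_k$ \emph{induces} an extension of $g$, given by $\beta_kG_k$ in the interior of $D$. It is $10C\eta_k$-continuous.

Since $E_k$ is weakly contractible, $g$ has $\delta$-continuous extensions for every $\delta>0$. If $d=\diam g(\partial D)<\frac{r_0}2$, they can be chosen with images of diameter at most $4d$.

Let $G$ be a $\delta$-continuous extension of $g$, where $2C\delta\leq r_0$. For large $k$, the map which equals $\alpha_kG$ in the interior and $g_k$ on the boundary is $2\delta$-continuous. By $(*)$, it is $2C\delta$-close to a continuous extension of $g_k$. For large $k$, the induced extension of $g$ is $\frac\delta2$-continuous and $3C\delta$-close to $G$.

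Iterating, we obtain a uniformly convergent sequence. Its limit is a continuous extension of $g$ which is $6C\delta$-close to $G$. Hence $Y$ is weakly contractible and locally $j$-connected for all $j$.
\end{proof}

\section{Reduction to a graph Lemma}

In this section and the next, $X$ has curvature bounded above by $1$ and dimension at most two.

\begin{definition}
A \emph{space over $X$} is a Hausdorff space $E$ with a local homeomorphism $q:E\to X$. A \emph{sheet} is an open subset of $E$ which $q$ maps homeomorphically onto a small ball. A \emph{patchwork} is a space over $X$ which is a union of finitely many sheets.
\end{definition}

Two sections of $q$ over a connected set coincide once they agree at one point. So, if some sheets have a common point, then $q$ maps their intersection homeomorphically onto the intersection of the corresponding balls. Pulling back the lengths of curves, we obtain a metric on any connected space over $X$ for which $q$ is a local isometry. Thus, such a space again has curvature bounded above and dimension at most two.

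The geometry of $X$ enters through the following lemma, whose proof is postponed to the next section. Graphs may be disconnected or empty.

\begin{lem}\label{lem_graph}
If $E$ is a patchwork and $B\subset X$ is a small ball, then $q^{-1}(B)$ is homotopy equivalent to a finite graph.
\end{lem}

\subsection{Open subsets}
The graph Lemma allows us to transfer Theorem~\ref{thm_whitehead} to $X$.

\begin{prop}\label{prop_open}
If $X$ is weakly contractible, then every open subset of $X$ is aspherical.
\end{prop}

\begin{proof}
Let $V$ be a finite union of small balls and suppose that $K\to V$ is a homotopy equivalence from a finite complex of dimension at most two. Let $B$ be another small ball. By Lemma~\ref{lem_graph}, there is a homotopy equivalence from a finite graph $\Gamma$ to $V\cap B$. Up to homotopy, the map $\Gamma\to V$ factors through a cellular map $\Gamma\to K$. Let $K'\supset K$ be the mapping cone of the latter; if $\Gamma$ is empty, we just add a point. Then $K'$ is a finite complex of dimension at most two. Since $B$ is contractible, $K\to V$ extends to a homotopy equivalence $K'\to V\cup B$.

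By compactness of spheres, it suffices to show that any finite union $V_0$ of small balls is aspherical. Adding one ball at a time, we find a homotopy equivalence $K_0\to V_0$ as above. This map is null-homotopic in $X$, hence in a finite union $V_1\supset V_0$ of small balls. Adding the new balls one at a time, we extend it to a homotopy equivalence $K_1\to V_1$. The inclusion $K_0\subset K_1$ is then null-homotopic.

Continuing, we obtain complexes $K_0\subset K_1\subset\cdots$ of dimension at most two, with null-homotopic inclusions. Their union is contractible. By Theorem~\ref{thm_whitehead}, $K_0$ is aspherical.
\end{proof}

\subsection{Towers}
Call a space $E$ over $X$ \emph{admissible} if it is weakly contractible and, for every small ball $B\subset X$, all components of $q^{-1}(B)$ are weakly contractible.

\begin{lem}\label{lem_cover}
Let $E$ be admissible and let $E'\subset E$ be a connected union of finitely many sheets. Then the universal covering of $E'$ is admissible.
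\end{lem}

\begin{proof}
By Proposition~\ref{prop_open}, applied to $E$, the space $E'$ is aspherical. So its universal covering is weakly contractible.

Let $B$ be a small ball and let $V$ be a component of $E'\cap q^{-1}(B)$. By Lemma~\ref{lem_graph}, it is homotopy equivalent to a graph. Let $W$ be the component of $q^{-1}(B)\subset E$ which contains $V$. Then $H_1(W)=0$, and $H_2(E'\cup W)=0$ by \eqref{eq_hom}. The Mayer--Vietoris sequence shows that $H_1(V)\to H_1(E')$ is injective. Thus a basis of the free group $\pi_1(V)$ is linearly independent in $H_1(E';\Q)$.

Again by \eqref{eq_hom}, we have $H_2(E')=0$, and therefore $H_2(\pi_1(E');\Q)=0$. By Theorem~\ref{thm_stallings}, the map $\pi_1(V)\to\pi_1(E')$ is injective. Hence each component of the preimage of $V$ in the universal covering of $E'$ is a universal covering of $V$. As such, it is weakly contractible.
\end{proof}

We now run a tower argument in the manner of \cite{Pa,Ho}.

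\begin{lem}\label{lem_tower}
Let $X$ be weakly contractible, let $Z$ be a simply connected compact polyhedron and let $f:Z\to X$ be continuous. For every $\eps>0$, the map $f$ lifts to an admissible patchwork which is a union of sheets of radius less than $\eps$, each meeting the image of the lift.
\end{lem}

\begin{proof}
Cover $Z$ by finitely many non-empty connected open sets $O_a$ such that $f(O_a)$ lies in a small ball $B_a$ of radius less than $\eps$. We construct admissible spaces $E_i$, lifts $f_i:Z\to E_i$ of $f$, and sheets $U^i_a\supset f_i(O_a)$ over $B_a$. We start with $E_0=X$.

Given $E_i$, the union $E_i'=\bigcup_aU^i_a$ is connected. Let $E_{i+1}$ be its universal covering, which is admissible by Lemma~\ref{lem_cover}. Lift $f_i$ to $f_{i+1}$, and let $U^{i+1}_a$ be the lift of $U^i_a$ which contains $f_{i+1}(O_a)$.

The finite set of pairs $(a,b)$ with $U^i_a\cap U^i_b\neq\emptyset$ can only shrink as $i$ grows. So it is the same for some $i$ and $i+1$. Since two sheets which meet agree over the whole intersection of their balls, the map $E'_{i+1}\to E'_i$ is then bijective, hence a homeomorphism. Its inverse is a section of the covering $E_{i+1}\to E'_i$. Therefore $E'_{i+1}=E_{i+1}$, and this is the required patchwork.
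\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm_factor}]
Let $f:Z\to X$ be continuous. Lifting $f$ to the universal covering of a component of $X$, we may assume that $X$ is weakly contractible. Choose $r_0$ for the compact set $f(Z)$ as in Section~\ref{sec_small}. Apply Lemma~\ref{lem_tower} to a sequence $\eps_k\to0$ with $2\eps_k<r_0$. We obtain admissible patchworks $q_k:E_k\to X$ and lifts $f_k:Z\to E_k$.

For $y,y'\in E_k$, let $d_k(y,y')$ be the infimum of $\diam q_k(c)$ over all curves $c$ from $y$ to $y'$. This is a metric which induces the topology of $E_k$, and $q_k$ is $1$-Lipschitz with respect to it. The set $f_k(Z)$ is $2\eps_k$-dense in $(E_k,d_k)$.

Let $r\leq r_0$. A set of $d_k$-diameter less than $r$ which contains $y$ lies in one component of $q_k^{-1}(B_r(q_k(y)))$. This component is weakly contractible and has $d_k$-diameter at most $2r$. So the spaces $(E_k,d_k)$ satisfy the local assumption of Lemma~\ref{lem_limit}.

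Fix a geodesic metric on $Z$. Then $d_k(f_k(u),f_k(v))$ is at most the diameter of the image under $f$ of a geodesic from $u$ to $v$. Hence these pseudometrics on $Z$ are bounded and equicontinuous, and a subsequence converges uniformly. Let $\psi:Z\to Y$ be the projection to the metric quotient of the limit. Then $Y$ is compact and is the Gromov--Hausdorff limit of this subsequence of the $E_k$. Moreover, $f=\bar f\circ\psi$ for a $1$-Lipschitz map $\bar f:Y\to X$.

We claim that the fibers of $\bar f$ are totally disconnected. Suppose that $\psi(u)$ and $\psi(v)$ lie in a connected subset of $\bar f^{-1}(x)$, and let $\delta>0$. There are points $u=u_0,\dots,u_m=v$ in $f^{-1}(x)$ with $|\psi(u_i),\psi(u_{i+1})|<\delta$. For large $k$, we can join $f_k(u_i)$ to $f_k(u_{i+1})$ by a curve which projects into $B_\delta(x)$. Thus $d_k(f_k(u),f_k(v))\leq2\delta$. As $\delta$ was arbitrary, $\psi(u)=\psi(v)$.

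By Hurewicz's theorem on dimension-lowering maps, $\dim Y\leq\dim f(Z)\leq2$. By Lemma~\ref{lem_limit}, $Y$ is an absolute retract.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cba} and Corollary~\ref{cor_complex}]
Let $k\geq2$. By Theorem~\ref{thm_factor}, any map $\Sph^k\to X$ factors through a surjection onto a contractible space. So it is null-homotopic within its own image. This proves Theorem~\ref{thm_cba}.

The barycentric subdivision of a simplicial $2$-complex is flag, so its all-right spherical metric is CAT(1), \cite[II.5.18]{BH}. This gives Corollary~\ref{cor_complex} for the metric topology. The weak topology yields the same weak homotopy type. In it, every sphere lies in a finite subcomplex, on which the two topologies agree. So the corollary holds for the weak topology as well.
\end{proof}

If $X$ is CAT(0), then all balls may be treated as small in these arguments. Lemma~\ref{lem_graph}, applied to a large ball, then shows that every patchwork is homotopy equivalent to a graph. This replaces Proposition~\ref{prop_open} in the proof of Lemma~\ref{lem_cover}. Hence Theorem~\ref{thm_whitehead} is not needed for complete spaces of non-positive curvature.

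\section{Proof of the graph Lemma}

We adapt Wegner's sweeping argument for convex sets in euclidean space, \cite{We}.

\subsection{Filtering the nerve}
Write $E$ as a finite union of sheets, and let $U_1,\dots,U_m$ be those which meet $q^{-1}(B)$. Set $B_j=q(U_j)$. Choose $z$ and $\Omega=\bar B_{10r}(z)$ for the balls $B,B_1,\dots,B_m$ as in Section~\ref{sec_small}.

The open sets $U_j\cap q^{-1}(B)$ cover $q^{-1}(B)$, and their non-empty intersections are contractible. By the nerve theorem \cite[4G.3]{Ha}, the space $q^{-1}(B)$ is homotopy equivalent to the nerve $\mathcal N$ of this covering. Choose closed concentric balls $B'\subset B$ and $B_j'\subset B_j$, so large that the sets
\[F_j=U_j\cap q^{-1}(B'\cap B_j')\]
still have nerve $\mathcal N$.

For a simplex $\sigma$ of $\mathcal N$, put $F_\sigma=\bigcap_{j\in\sigma}F_j$. This set is mapped homeomorphically onto the closed convex set $\bigcap_{j\in\sigma}q(F_j)\subset\Omega$. So the function $\ell=|z,q(\cdot)|$ attains its minimum on $F_\sigma$ at a unique point $y_\sigma$. If $\tau$ is a face of $\sigma$, then either $y_\tau=y_\sigma$ or $\ell(y_\tau)<\ell(y_\sigma)$.

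List the distinct points $y_\sigma$ as $y_1,\dots,y_s$, in such a way that $\ell(y_i)$ is non-decreasing. The simplices $\sigma$ with $y_\sigma\in\{y_1,\dots,y_i\}$ then form a subcomplex $\mathcal N_i$. We have $\mathcal N_0=\emptyset$ and $\mathcal N_s=\mathcal N$.

Fix $i$ and let $\Delta$ be the simplex spanned by all $j$ with $y_i\in F_j$. Every $\sigma$ with $y_\sigma=y_i$ is a face of $\Delta$, and $y_\Delta=y_i$. Therefore
\[\mathcal N_i=\mathcal N_{i-1}\cup\Delta,\]
and $L=\mathcal N_{i-1}\cap\Delta$ consists of the faces $\tau$ of $\Delta$ with $\ell(y_\tau)<\ell(y_i)$.

\subsection{The attaching complex}
The bound on the dimension is used in the following step.

\begin{lem}\label{lem_chordal}
Every component of $L$ is contractible.
\end{lem}

\begin{proof}
We may assume that $L$ is non-empty. Choose $t<\ell(y_i)$ larger than all $\ell(y_\tau)$ with $\tau\in L$. A face $\tau$ of $\Delta$ belongs to $L$ if and only if $\bigcap_{j\in\tau}q(F_j)$ meets $\bar B_t(z)$.

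Let $\Delta'$ be any face of $\Delta$. Consider the family formed by $\bar B_t(z)$ and the sets $q(F_j)$ with $j\in\Delta'$. Its nerve is the union of $\Delta'$ with the cone over $L\cap\Delta'$. This is homotopy equivalent to the suspension of $L\cap\Delta'$.

Each member of the family is an intersection of closed balls. Replace these by open balls whose radii are larger by $\eps$. By the intersection property in Section~\ref{sec_small}, the nerve does not change if $\eps$ is small. So it is homotopy equivalent to an open subset of the contractible ball $B_{10r}(z)$. From \eqref{eq_hom} we deduce
\[H_k(L\cap\Delta')=0\qquad\text{for all }k\geq1\text{ and all faces }\Delta'\text{ of }\Delta.\]

In particular, $L\cap\Delta'$ is never the boundary of a face $\Delta'$ of dimension at least two. Hence $L$ is a flag complex. Likewise, its $1$-skeleton has no induced cycle of length at least four. By Dirac's theorem \cite{Di}, a finite graph without such cycles has a vertex whose neighbors are pairwise adjacent. In $L$, this vertex is either isolated or has a simplex as its link. In the second case, deleting it does not change the homotopy type. In both cases the remaining complex is again flag and without such cycles, and the lemma follows by induction.
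\end{proof}

\subsection{Conclusion}
By Lemma~\ref{lem_chordal}, the complex $\mathcal N_i$ is homotopy equivalent to $\mathcal N_{i-1}$ with a cone attached along a finite set. By induction on $i$, the nerve $\mathcal N$ is homotopy equivalent to a finite graph. This proves Lemma~\ref{lem_graph}. \qed

\end{document}
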